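\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Quasiconformal uniformization of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a complete simply connected Riemannian $d$-manifold with sectional curvature in $[-b^2,-1]$ is quasiconformally equivalent to a bounded Jordan domain in $\R^d$ whenever $b<(d-1)/(d-2)$. A solvable Lie group shows that this constant is optimal. For each $b>1$ we also find the least dimension of a real hyperbolic space into which all such manifolds embed quasiisometrically.
\end{abstract}

{\small {\bf Mathematics Subject Classification (2020).} 30C65, 30L10, 53C20, 53C23.}

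\section{Introduction}

This paper proves a quasiconformal uniformization theorem for negatively curved manifolds, with the sharp pinching constant in every dimension.

Let $b\ge 1$. Call a Riemannian manifold $X$ {\it $b$-pinched} if it is complete and simply connected and its sectional curvature lies in $[-b^2,-1]$. We denote its ideal boundary by $\partial X$ and put $\ol X=X\cup\partial X$. A homeomorphism $f$ between Riemannian manifolds is {\it $K$-quasiconformal} if at every point $x$
$$\limsup_{r\to 0}\frac{\max\{d(fx,fy): d(x,y)=r\}}{\min\{d(fx,fy): d(x,y)=r\}}\le K.$$

A pinched surface is conformally equivalent to the disk. In dimension $d\ge 3$ the ball cannot serve as a model, even for quasiconformal maps and for $b$ close to $1$: Pansu's conformal dimension \cite{P2} distinguishes a continuum of negatively curved solvable Lie groups. If the model may be any domain of $\R^d$, there is a precise threshold.

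\begin{Th}\label{main1}
Let $d\ge 3$ and $b<\frac{d-1}{d-2}$. Every $b$-pinched $d$-manifold $X$ admits a quasiconformal homeomorphism onto a bounded domain $\Omega\subset\R^d$ that extends to a homeomorphism $\ol X\to\ol\Omega$, quasisymmetric on $\partial X$.

For every $b\ge\frac{d-1}{d-2}$ there is a homogeneous $b$-pinched $d$-manifold that is not quasiconformally equivalent to any domain in $\R^d$.
\end{Th}

In dimension $3$ the condition is strict quarter pinching. Theorem \ref{main1} is the case $m=n+1=d$ of the next two results, which allow any pinching.

\begin{Th}\label{main2}
Let $X$ be a $b$-pinched manifold of dimension $n+1\ge 3$, let $m>1+(n-1)b$ be an integer, and let $k=m-n$. There is a continuous surjection $H:\ol X\times S^{k-1}\to S^m$ with the following properties.
\begin{enumerate}
\item For $\xi\in\partial X$ the point $\zeta(\xi)=H(\xi,v)$ is independent of $v$, and $\zeta:\partial X\to S^m$ is a quasisymmetric embedding.
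\item $H$ restricts to a $K$-quasiconformal homeomorphism from $X\times S^{k-1}$ onto $S^m\setminus\zeta(\partial X)$, where $K=K(n,m,b)$.
\item For every $L$-biLipschitz homeomorphism $\gamma$ of $X$, the rule $H(p,v)\mapsto H(\gamma p,v)$ defines a $K'$-quasiconformal homeomorphism of $S^m$, where $K'=K'(n,m,b,L)$.
\end{enumerate}
Moreover, $X$ embeds quasiisometrically in the real hyperbolic space $\Hy^{m+1}$.
\end{Th}

In particular the isometry group of $X$ acts on $S^m$ as a uniformly quasiconformal group.

Let $X_b$ be the solvable Lie group $\R^n\rtimes\R$ with the left invariant metric
$$dt^2+e^{2t}dx_1^2+e^{2bt}(dx_2^2+\cdots+dx_n^2).$$
Its curvature operator has eigenvalues $-1,-b,-b^2$, so it is $b$-pinched.

\begin{Th}\label{main3}
Let $n\ge2$, $b>1$ and $m\le 1+(n-1)b$. Then $X_b$ does not embed quasiisometrically in $\Hy^{m+1}$. If $m>n$, no component of $X_b\times S^{m-n-1}$ is quasiconformally equivalent to a domain in $S^m$.
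\end{Th}

Ideal boundaries of negatively curved solvable groups tend to be very rigid. Pansu \cite{P1} found the first instances, and Xie \cite{X} proved that on a large class of Carnot groups all quasiconformal self-maps are biLipschitz. We do not address the conjecture in \cite{X} on the extent of that rigidity. Our subject is the complementary question of when a negatively curved manifold, together with its boundary and its isometries, can be realized in Euclidean quasiconformal geometry.

Here is the earlier work on that question. Bonk and Schramm \cite{BS}, using Assouad's theorem \cite{A}, embedded every pinched manifold quasiisometrically in a real hyperbolic space of some large dimension. Bonk, Heinonen and Koskela \cite{BHK} uniformized Gromov hyperbolic spaces by abstract uniform metric spaces. Tukia's quasiconformal group \cite{T}, which preserves the product of a line and a snowflake curve, is the prototype of Theorem \ref{main2}; it corresponds to $X_b$ with $n=2$ and $b=\log4/\log3$. David and Toro \cite{DT} constructed snowflaked hyperplanes of small dimensional excess in all dimensions, and bending constructions for particular negatively curved manifolds appear in Gromov and Thurston \cite{GT}. Theorem \ref{main3} is essentially due to Pansu \cite{P2,P3}, and we include a short proof.

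The new content is Theorem \ref{main2}. We embed larger and larger geodesic spheres of $X$ in $S^m$, each inside a tube around the previous one. The passage from one sphere to the next uses the corrugation scheme of Nash \cite{N} and Kuiper \cite{Ku}, with spirals in place of waves. The spirals let the new tube occupy a fraction of the volume of the old one that does not depend on how much the metric is stretched.

Section \ref{prelim} contains background. Section \ref{roll} proves the corrugation statement. In Sections \ref{constr} and \ref{bdry} we construct $H$ and study it at infinity, which proves Theorem \ref{main2}. Theorem \ref{main3} is proved in Section \ref{sharp}, and Section \ref{examples} gives examples.

\section{Preliminaries}\label{prelim}

We fix notation for ideal boundaries (Subsection \ref{ideal}) and bounded geometry (Subsection \ref{bg}), and record the properties of geodesic spheres that we need (Subsection \ref{spheres}).

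\subsection{Ideal boundaries}\label{ideal}

Let $X$ be $b$-pinched with base point $o$, and let $(p|q)_o$ be the Gromov product on $\ol X$. We give $\partial X$ a visual metric, comparable to $e^{-(\xi|\eta)_o}$. An embedding $f$ of metric spaces is {\it quasisymmetric} if there is a homeomorphism $\theta$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\theta(t)\,d(fx,fz)$. It is {\it power quasisymmetric} if one can take $\theta(t)=C\max\{t^\alpha,t^{1/\alpha}\}$.

We use two standard facts, see \cite[Sections 5--8]{BS}. First, a quasiisometric embedding between pinched manifolds induces a power quasisymmetric embedding of their boundaries, and every such embedding of boundaries arises in this way. Second, if $\gamma$ is an $L$-biLipschitz homeomorphism of $X$, then
\begin{equation}\label{gp}
\big|(\gamma p|\gamma\xi)_{\gamma o}-(\gamma q|\gamma\xi)_{\gamma o}\big|\le C(L)\big(1+|(p|\xi)_o-(q|\xi)_o|\big)
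\end{equation}
for $\xi\in\partial X$ and $p,q\in\ol X\setminus\{\xi\}$.

\subsection{Bounded geometry}\label{bg}

Throughout, $\Sigma=S^n$, $k=m-n\ge1$, and $B_s$ is the closed ball $\{|y|\le s\}$ in $\R^k$. A family of metrics $g$ on $\Sigma$ has {\it bounded geometry} if the injectivity radius has a uniform positive lower bound and the curvature and each of its covariant derivatives are uniformly bounded. A family of tensors is {\it bounded} with respect to these metrics if the tensors and each of their covariant derivatives are uniformly bounded. For two metrics we write $G\approx_\eps G'$ if $e^{-\eps}G'\le G\le e^\eps G'$.

We need the following smoothing theorem, which is proved with the Ricci flow.

\begin{Th}[Shi \cite{S}, Kapovitch \cite{Ka}]\label{smooth}
Let $\delta>0$. A complete metric with sectional curvature in $[-b^2,-1]$ is $(1+\delta)$-biLipschitz to a complete metric with sectional curvature in $[-b^2-\delta,-1+\delta]$ for which each $|\nabla^lR|$ is bounded in terms of $l$, $b$, $\delta$ and the dimension.
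\end{Th}

The hypothesis of Theorem \ref{main2} is an open condition on $b$, and its conclusions survive a biLipschitz change of metric. After rescaling and increasing $b$ slightly, we may therefore assume that all covariant derivatives of the curvature of $X$ are bounded.

\subsection{Geodesic spheres}\label{spheres}

Identify $\Sigma$ with the unit sphere in $T_oX$ and, through geodesic rays, with $\partial X$. Let $g^t$ be the pullback of the metric of $X$ under $x\mapsto\exp_o(tx)$.

\begin{Le}\label{sph}
The metrics $g^t$, $t\ge1$, have bounded geometry. For fixed $T>0$, the tensors $g^{t+T}$ are bounded with respect to $g^t$, and
\begin{equation}\label{rauch}
e^{2T}g^t\le g^{t+T}\le 4e^{2bT}g^t.
\end{equation}
\end{Le}

\begin{proof}
Let $u=d(o,\cdot)$, $\nu=\nabla u$ and $A=\nabla\nu$. By comparison, the eigenvalues of $A$ on $\nu^\perp$ lie in $[\coth u,\,b\coth bu]$. Integration gives (\ref{rauch}).

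We claim that each $U_l=\nabla^lu$, $l\ge1$, is uniformly bounded on $\{u\ge1\}$. This holds for $l\le2$. Let $l\ge3$ and assume it for smaller $l$. Differentiating $|\nabla u|^2=1$ a total of $l-1$ times and commuting derivatives shows that the components of $U_l$ with an entry $\nu$ are bounded. Differentiating $l$ times gives
$$(\nabla_\nu U_l)(Y_1,\dots,Y_l)+\sum_iU_l(Y_1,\dots,AY_i,\dots,Y_l)=O(1)$$
for unit vectors $Y_i$. Since $A\ge1$ on $\nu^\perp$, the norm $a$ of the restriction of $U_l$ to $\nu^\perp$ satisfies $a'\le-la+C$ along each ray. At $u=1$ it is bounded in terms of the curvature bounds. The claim follows.

So in normal coordinates the spheres are locally graphs with uniformly bounded derivatives, and the time $T$ flow of $\nu$ has uniformly bounded derivatives. This proves the remaining assertions.
\end{proof}

\section{Rolling up a tube}\label{roll}

The goal of this Section is the following Proposition. Its point is that $c$ does not depend on the ratio of $g'$ to $g$. Up to the value of $c$, the thickness $\tau$ is the largest that volume permits.

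\begin{Prop}\label{fold}
For every $\eps\in(0,1)$ there is $c=c(n,k,\eps)\in(0,\frac12)$ with the following property. Consider a family of pairs $(g,g')$ of metrics on $\Sigma$ such that the metrics $g$ have bounded geometry, $g'$ is bounded with respect to $g$, and $g'\ge2g$. Let $J=d\mathrm{vol}_{g'}/d\mathrm{vol}_g$. Then there are $r_0,C>0$, depending on the family, such that for every pair and every $0<r\le r_0$ there is a diffeomorphism $\Phi$ of $\Sigma\times\R^k$ satisfying:
\begin{enumerate}
\item $\Phi$ is the identity outside $\Sigma\times B_{r/2}$. For the metric $g+dy^2$ it is $C$-biLipschitz and moves points by at most $Cr$.
\item Let $\tau=c\,r\,J^{-1/k}$. On $\{|y|\le\tau(x)\}$ we have
$$\Phi^*(g+dy^2)\approx_\eps g'+dy^2\qquad\text{and}\qquad|\nabla d\Phi|\le1/\tau,$$
where the source carries the metric $g'+dy^2$ and the target $g+dy^2$.
\end{enumerate}
\end{Prop}

We begin in the plane, with coordinates $(s,t)$.

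\begin{Le}\label{plane}
For every $\eps\in(0,1)$ there are $c_1\in(0,\frac14)$ and diffeomorphisms $P=P_{L,w}$ of $\R^2$, depending smoothly on $(L,w)\in[1,\infty)\times(0,\frac18]$, such that:
\begin{enumerate}
\item $P$ commutes with $(s,t)\mapsto(s+1,t)$, it is the identity where $|t|\ge w$, and $P_{1,w}=\mathrm{id}$.
\item $P$ maps the strip $\{|t|\le c_1w/L\}$ into $\{|t|\le w/2\}$. On this strip $P^*(ds^2+dt^2)\approx_\eps L^2ds^2+dt^2$, and with respect to these two flat metrics $|\nabla dP|\le L/(c_1w)$.
\end{enumerate}
\end{Le}

\begin{proof}
In this proof $C$ and $c_0$ denote positive absolute constants. Fix a smooth nonincreasing function $\psi$ equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac15,\infty)$. For $u\ge0$ consider the double spiral
$$\beta_u=\{\pm\varrho\, e^{iu\psi(\varrho)}:\varrho\ge0\}.$$
It is a smooth embedded curve that coincides with the real axis outside the disk of radius $\frac14$. Its length in that disk is
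$$2\int_0^{1/4}\big(1+u^2\varrho^2\psi'(\varrho)^2\big)^{1/2}d\varrho,$$
which increases strictly with $u$ and is at least $c_0u$. Its tangent direction has argument $u\psi+\arctan(u\varrho\psi')$. Hence its curvature is at most $C(1+u)$, and the derivative of the curvature with respect to arc length is at most $C(1+u)^2$.

Two points of $\beta_u$ at distance $\delta\le c_0/(1+u)$ are joined by a subarc of length at most $C\delta$. This is clear if both have modulus at most $\frac18$. Otherwise both have modulus at least $\frac1{16}$, so their arguments differ by at most $C\delta$ modulo $2\pi$. Their values of $u\psi$ differ by at most $Cu\delta<1$. So they lie on the same arm, and their values of $u\psi$ differ by at most $C\delta$. Since $\varrho$ and $u\psi$ are monotone along an arm, the assertion follows. Together with the curvature bound, it shows that the normal segments of length $c_0/(1+u)$ are disjoint, after decreasing $c_0$.

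Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For each integer $j$ with $1\le j<1/w-1$, replace the $s$-axis near $(jw,0)$ by a copy of $\beta_{u\chi(1/w-j)}$ scaled by $w$. Extend the result periodically, with period $1$. We get a curve in $\{|t|\le w/4\}$ that depends smoothly on $(u,w)$. Its length per period $\ell(u,w)$ increases strictly from $1$ to $\infty$ with $u$. At least $1/(2w)$ of its spirals in each period have parameter $u$, so $1+u\le C\ell$.

For given $(L,w)$, the values of $u$ with $|\log(\ell/L)|<\eps/10$ form a nonempty interval. By a partition of unity we choose such a value $u(L,w)$ smoothly, with $u(1,w)=0$. Parametrize the corresponding curve as $\gamma(s)$, with speed $\ell$ and $\gamma(0)=0$. Let $\nu$ be its unit normal and $\kappa$ its curvature, and put
$$E_{L,w}(s,t)=\gamma(s)+t\nu(s).$$
Then $E_{1,w}=\mathrm{id}$ and $E_{L,w}^*(ds^2+dt^2)=\ell^2(1-t\kappa)^2ds^2+dt^2$. We have $|\kappa|\le CL/w$, and the derivative of $\kappa$ with respect to arc length is at most $C(L/w)^2$. So for small $c_1=c_1(\eps)$, the map $E_{L,w}$ embeds $\{|t|\le2c_1w/L\}$ and satisfies (2).

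Finally regard $L$ as time. Multiply the velocity $\partial_LE_{L,w}$ by a cutoff function of $tL/(c_1w)$ that equals $1$ on $[-1,1]$ and has support in $(-2,2)$. This gives a time dependent periodic vector field on the plane, supported in $\{|t|<w\}$. Its flow from time $1$ to time $L$ agrees with $E_{L,w}$ on $\{|t|\le c_1w/L\}$, because these strips decrease with $L$. We take this flow as $P_{L,w}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fold}]
Constants implicit in $O(\cdot)$ may depend on the family, but not on the pair or on $r$.

{\it Step 1: decomposition.} Let $\delta>0$ be small, depending on the family. Take a maximal $\delta$-separated set $\{x_\alpha\}$ in $(\Sigma,g)$ and a bounded family of functions $\chi_\alpha$, supported in $B(x_\alpha,2\delta)$, with $\sum\chi_\alpha^2=1$. The balls $B(x_\alpha,3\delta)$ can be colored with $N_0(n)$ colors so that balls of the same color are disjoint. In normal coordinates at $x_\alpha$, freeze the coefficients of $g'-g$ and write the result as $\sum_{i=1}^nd\varphi_{\alpha i}^2$ with independent linear functions $\varphi_{\alpha i}$. For small $\delta$,
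\begin{equation}\label{nash}
g'':=g+\sum_{\alpha,i}\chi_\alpha^2\,d\varphi_{\alpha i}^2\approx_{\eps/2}g'.
\end{equation}

Add the terms in $nN_0$ groups, one for each color and each $i$. Each addition takes a metric $h$ to a metric
\begin{equation}\label{elem}
h_+=h+(L^2-1)\,\frac{d\varphi^2}{|d\varphi|_h^2}.
\end{equation}
Here $\varphi$ is defined on disjoint balls of radius $3\delta$, and $L\ge1$ is a smooth function equal to $1$ outside the concentric balls of radius $2\delta$. The volume form is multiplied by $L$. Multiplying $\varphi$ by a constant, we may assume $|d\varphi|_h\le1$.

Split each such addition into $k$ successive additions of the form (\ref{elem}), each with $L^{1/k}$ in place of $L$, and assign to these the coordinates $y_1,\dots,y_k$ of $\R^k$ in turn. We now pass from $g$ to $g''$ in $N=nkN_0$ elementary steps. All their data are bounded. For each $l$, the product of the factors $L$ of the steps assigned to $y_l$ is $(d\mathrm{vol}_{g''}/d\mathrm{vol}_g)^{1/k}$.

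{\it Step 2: one elementary step.} Take $c_1$ and $P$ from Lemma \ref{plane}, with $\eps/(4N)$ in place of $\eps$. At each stage we keep a tube
$$\{(x,y):|y_i|\le r\,w_i(x)\text{ for all }i\},$$
starting with $w_i=w_*:=1/(8\sqrt k)$. In a step (\ref{elem}) assigned to $y_l$, the new tube is obtained by replacing $w_l$ by $c_1w_l/L$ and every other $w_i$ by $w_i/2$. The functions $\log w_i$ are bounded and independent of $r$.

Let $V=\nabla\varphi/|\nabla\varphi|^2$ and $\sigma=|V|\ge1$, both computed with $h$, and let $\mathrm{Fl}^a$ be the flow of $V$. Let $y'$ denote the coordinates other than $y_l$. Fix a smooth function $0\le\vartheta\le1$ on $\R^{k-1}$ that equals $1$ on $[-w_*,w_*]^{k-1}$ and is supported in $[-2w_*,2w_*]^{k-1}$; if $k=1$, take $\vartheta=1$. Put
$$s=\frac{\varphi(x)}r,\qquad t=\frac{y_l}{r\sigma(x)},\qquad(\tilde s,\tilde t)=P_{1+(L(x)-1)\vartheta(y'/r),\;w_l(x)/\sigma(x)}(s,t),$$
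and define
$$\phi(x,y_l,y')=\big(\mathrm{Fl}^{\,r(\tilde s-s)}(x),\;r\sigma(x)\tilde t,\;y'\big).$$
This map is the identity where $L=1$, so it extends by the identity to $\Sigma\times\R^k$. It is also the identity outside $\Sigma\times B_{r/2}$.

The parameters of $P$ range over a compact set, and $P-\mathrm{id}$ is periodic in $s$. Hence $\phi$ moves points by $O(r)$, and the dependence of $L$, $w_l$, $\sigma$, $V$ on $x$ contributes $O(r)$ to $d\phi$ and $O(1)$ to $\nabla d\phi$. Consider the splitting
$$\langle V,\partial_{y_l}\rangle\oplus\ker d\varphi\oplus\R^{k-1},$$
which is orthogonal for both $h+dy^2$ and $h_+ +dy^2$. Up to $O(r)$, the differential $d\phi$ is block triangular. Its first diagonal block is $dP$, in the basis $V,\sigma\partial_{y_l}$, and the other two are identities. The off-diagonal block is $O(1)$ and vanishes where $\vartheta=1$. So for small $r$ the map $\phi$ is a local diffeomorphism with $|d\phi|+|d\phi^{-1}|=O(1)$. It is proper, hence a covering map, and points with large $|y|$ have one preimage. So it is a uniformly biLipschitz diffeomorphism.

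On the new tube $\vartheta=1$. By Lemma \ref{plane}, for small $r$ the map $\phi$ sends the new tube into the old one, and on the new tube
$$\phi^*(h+dy^2)\approx_{\eps/(2N)}h_++dy^2,\qquad|\nabla d\phi|\le\frac{2L}{c_1rw_l}.$$

{\it Step 3: composition.} Let $\Phi=\phi_1\circ\cdots\circ\phi_N$, where $\phi_j$ is the map of the $j$-th step. Then (1) holds. By Step 1, each final width $w_i$ is at least $c_2J^{-1/k}$, where $c_2=c_2(n,k,\eps)$. On the final tube, Step 2 and (\ref{nash}) give $\Phi^*(g+dy^2)\approx_\eps g'+dy^2$. The widths decrease from step to step, so for small $r$ the chain rule gives
$$|\nabla d\Phi|\le C(n,k,\eps)\,J^{1/k}/r+O(1)$$
on that tube. The last term accounts for the difference between the connections of $g'$ and $g''$, and it is at most $1/r$ for small $r$. So (2) holds with a constant $c$ that depends only on $n,k,\eps$.
\end{proof}

\section{Construction of the quasiconformal map}\label{constr}

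In this Section we prove part (2) of Theorem \ref{main2}. We shall apply Proposition \ref{fold} infinitely many times, and the following Lemma keeps the errors from accumulating. From now on $\eps=1/10$, and $c$ is the corresponding constant of the Proposition.

Let $\mathcal G$ be the family of metrics $r^{-2}g^t$ with $t\ge1$ and $0<r\le1$. It has bounded geometry. For $g\in\mathcal G$, call a metric $G$ on $\Sigma\times B_1$ {\it $g$-admissible} if
$$\tfrac12(g+dy^2)\le G\le2(g+dy^2)\qquad\text{and}\qquad|\nabla G|\le1,$$
where the connection and the norm are those of $g+dy^2$.

\begin{Le}\label{reset}
There are $a\in(0,\frac12)$ and $A\ge1$, depending only on $k$ and the bounds for $\mathcal G$, with the following property. If $g\in\mathcal G$ and $G$ is $g$-admissible, then there is a diffeomorphism $\Theta$ of $\Sigma\times B_1$, equal to the identity outside $\Sigma\times B_{1/2}$, such that
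$$\Theta^*G\approx_{3\eps}16g+dy^2\quad\text{and}\quad|\nabla(\Theta^*G)|\le A\qquad\text{on }\Sigma\times B_a.$$
For the metric $g+dy^2$, the map $\Theta$ is $A$-biLipschitz and moves points by at most $A$.
\end{Le}

\begin{proof}
Along $\Sigma\times\{0\}$, the metric $G$ is a uniformly Lipschitz inner product on $T\Sigma\oplus\R^k$. Mollifying at a fixed small scale gives an inner product $\tilde G\approx_\eps G$ that is bounded with respect to $g$. Let $\tilde g$ be its restriction to $T\Sigma$. Completing the square, write
$$|(v,\eta)|^2_{\tilde G}=|v-M\eta|_{\tilde g}^2+|S^{-1}\eta|^2.$$
Here $M(x):\R^k\to T_x\Sigma$ is linear and $S(x)$ is a positive definite symmetric matrix. Both $M$ and $\log S$ are bounded.

Multiply the vector fields $(0,(\log S)y)$ and $(My,0)$ by a fixed cutoff function of $y$ that equals $1$ near $0$ and is supported in $B_{1/2}$. Let $\Theta_1$ be the time one map of the first followed by the time one map of the second. The derivatives of $\Theta_1^{\pm1}$ are uniformly bounded. The map $\Theta_1$ fixes $\Sigma\times\{0\}$, where its differential is $(v,\eta)\mapsto(v+MS\eta,S\eta)$. This differential pulls $\tilde G$ back to $\tilde g+dy^2$. Since $\Theta_1^*G$ is uniformly Lipschitz, there is a uniform $r_1\in(0,1)$ such that $\Theta_1^*G\approx_{2\eps}\tilde g+dy^2$ on $\Sigma\times B_{r_1}$.

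The pairs $(\tilde g,16g)$ form a family as in Proposition \ref{fold}. Apply the Proposition with one fixed value of $r\le r_1$ to obtain $\Phi$, and let $a$ be a uniform lower bound for $\tau$. Then $\Theta=\Theta_1\circ\Phi$ has the required properties.
\end{proof}

We next choose a large number $T$, and after that a small number $r\in(0,1)$. The constants $a$ and $A$ depend on neither. For $j\ge0$ put
$$g_j=r^{-2}g^{1+jT}.$$
Let $\lambda_1^2\le\cdots\le\lambda_n^2$ be the eigenvalues of $g_{j+1}$ with respect to $g_j$, and define a smooth function on $\Sigma$, independent of $r$, by
$$\rho_j=6\,(\lambda_1^{-2}+\cdots+\lambda_n^{-2})^{1/2}.$$
Then $\rho_j^2g_{j+1}\ge36g_j$. By (\ref{rauch}),
\begin{equation}\label{room}
\frac{\lambda_1\cdots\lambda_n}{\lambda_1^m}\le2^{n-1}e^{(1+(n-1)b-m)T}.
\end{equation}
The right side tends to $0$ as $T\to\infty$. This is the only use of the inequality $m>1+(n-1)b$ in the construction.

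Let $J_j=4^{-n}\rho_j^n\lambda_1\cdots\lambda_n$ be the ratio of the volume forms of $\rho_j^2g_{j+1}$ and $16g_j$, and put $\tau_j=c\,a\,J_j^{-1/k}$. We have
$$\rho_j\le\frac{6\sqrt n}{\lambda_1}\le6\sqrt n\,e^{-T},\qquad\Big(\frac{\rho_j}{\tau_j}\Big)^k\le\frac{\rho_j^m\lambda_1\cdots\lambda_n}{(ca)^k}.$$
So by (\ref{room}), both $\rho_j$ and $\rho_j/\tau_j$ tend to $0$ as $T\to\infty$, uniformly on $\Sigma$ and in $j$. For fixed $T$, the functions $\rho_j$ have a positive lower bound $\rho_*$.

\begin{Le}\label{step}
For suitable $T$ and $r$, there is a constant $D$ with the following property. If $G_j$ is $g_j$-admissible, then there is a diffeomorphism $\Xi_j$ of $\Sigma\times B_1$, equal to the identity outside $\Sigma\times B_{1/2}$, such that the map
$$\Psi_j(x,y)=\Xi_j(x,\rho_j(x)y)$$
makes $G_{j+1}:=\rho_j^{-2}\Psi_j^*G_j$ a $g_{j+1}$-admissible metric. For $g_j+dy^2$, the map $\Xi_j$ is $D$-biLipschitz and moves points by at most $D$. Moreover $\rho_j\le\frac14$ and $|d\log\rho_j|_{g_{j+1}}\le\frac12$.
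\end{Le}

\begin{proof}
Let $\Theta_j$ be given by Lemma \ref{reset} for $G_j$. By Lemma \ref{sph}, for fixed $T$ the pairs $(16g^{1+jT},\rho_j^2g^{1+(j+1)T})$ form a family as in Proposition \ref{fold}. For small $r$, apply the Proposition with parameter $ar$, and then multiply all lengths, including the coordinate $y$, by $1/r$. We obtain diffeomorphisms $\Phi_j$, equal to the identity outside $\Sigma\times B_{a/2}$, such that on $\{|y|\le\tau_j\}$
$$\Phi_j^*(16g_j+dy^2)\approx_\eps h:=\rho_j^2g_{j+1}+dy^2,\qquad|\nabla d\Phi_j|\le1/\tau_j.$$
Put $\Xi_j=\Theta_j\circ\Phi_j$. It has uniform biLipschitz constant and displacement. On $\{|y|\le\tau_j\}$,
$$\Xi_j^*G_j\approx_{4\eps}h,\qquad|\nabla^h(\Xi_j^*G_j)|_h\le C_m(A+1/\tau_j),$$
where $C_m$ depends only on $m$. Fix $T\ge1$ so large that for all $j$
$$\rho_j\le\min\{\tau_j,\tfrac14\}\qquad\text{and}\qquad C_m(A\rho_j+\rho_j/\tau_j)\le\tfrac12.$$

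Pull back to $\Sigma\times B_1$ by $(x,y)\mapsto(x,\rho_jy)$ and multiply by $\rho_j^{-2}$. This turns $\Xi_j^*G_j$ into $G_{j+1}$, and it turns $h$ into
$$h'=g_{j+1}+|dy+y\,d\log\rho_j|^2.$$
Now that $T$ is fixed, $d\log\rho_j$ and its covariant derivative are $O(r)$ with respect to $g_{j+1}$, uniformly in $j$. Hence $h'$ differs from $g_{j+1}+dy^2$ by $O(r)$ in the $C^1$ norm. Also
$$G_{j+1}\approx_{4\eps}h',\qquad|\nabla^{h'}G_{j+1}|_{h'}\le C_m(A\rho_j+\rho_j/\tau_j)+O(r).$$
As $e^{4\eps}<2$, the metric $G_{j+1}$ is $g_{j+1}$-admissible once $r$ is small.
\end{proof}

The numbers $T$ and $r$ are now fixed. From here on, all constants, including those implicit in $\asymp$, depend only on $n,m,b$ unless stated otherwise.

Start with $G_0=g_0+dy^2$ and apply Lemma \ref{step} repeatedly. View $S^m$ as the unit sphere in $\R^{n+1}\times\R^k$, and define embeddings $F_j:\Sigma\times B_1\to S^m$ and positive functions $W_j$ on $\Sigma\times B_1$ by
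$$F_0(x,y)=\frac{(x,y)}{|(x,y)|},\quad F_{j+1}=F_j\circ\Psi_j,\qquad W_0=1,\quad W_{j+1}=\rho_j\cdot(W_j\circ\Psi_j).$$
By induction $(\Psi_0\circ\cdots\circ\Psi_{j-1})^*G_0=W_j^2G_j$. Since $G_j$ is admissible, for every tangent vector $Y$
\begin{equation}\label{conf}
|dF_j(Y)|\asymp W_j\,|Y|_{g_j+dy^2}.
\end{equation}
Admissibility also gives $|d\Psi_j|\le2\rho_j\le\frac12$, so by induction
\begin{equation}\label{harnack}
|d\log W_j|_{g_j+dy^2}\le1,\qquad W_j\le4^{-j}.
\end{equation}

Let $N_j=F_j(\Sigma\times B_1)$. Then $N_{j+1}\subset F_j(\Sigma\times B_{1/2})$. Put $Z=\bigcap_jN_j$. Define $H$ on $X\times S^{k-1}$ by
\begin{align*}
H(\exp_ou,\,v)&=\frac{(u,v)}{|(u,v)|}&&\text{for }|u|\le1,\\
H\big(\exp_o((1+(j+s)T)x),\,v\big)&=F_j\circ\Xi_j\big(x,\rho_j(x)^sv\big)&&\text{for }x\in\Sigma,\ 0\le s\le1.
\end{align*}
The second formula gives $F_j(x,v)$ at $s=0$ and $F_{j+1}(x,v)$ at $s=1$, so the pieces fit together. The first piece is a homeomorphism onto $S^m\setminus\mathrm{int}\,N_0$, and the $j$-th shell is mapped homeomorphically onto $N_j\setminus\mathrm{int}\,N_{j+1}$. So $H$ is a homeomorphism onto $S^m\setminus Z$.

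By Lemma \ref{sph}, the map $(x,s,v)\mapsto(x,\rho_j(x)^sv)$ from the $j$-th shell of $X\times S^{k-1}$ to $(\Sigma\times B_1,\,g_j+dy^2)$ distorts lengths of tangent vectors by a bounded factor. So does $\Xi_j$. By (\ref{conf}), the differential of $H$ stretches all directions by comparable amounts. Since $\rho_*\le\rho_j\le1$, these amounts are also comparable on the two sides of the boundary between two shells. Hence $H$ is $K$-quasiconformal.

\section{Behavior at infinity}\label{bdry}

In this Section we identify $Z$ with $\partial X$ and finish the proof of Theorem \ref{main2}.

Let $d_j$ be the distance of $g_j$; thus $d_j\le\frac12d_{j+1}$. For $z\in N_j$, let $\pi_j(z)\in\Sigma$ be the first component of $F_j^{-1}(z)$, and let $\omega_j(z)=W_j(F_j^{-1}(z))$. For $z\in N_{j+1}$ we have $d_j(\pi_jz,\pi_{j+1}z)\le D$ and
\begin{equation}\label{omega}
\rho_*\le\omega_{j+1}(z)/\omega_j(z)\le\tfrac14.
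\end{equation}
Summing the first estimate gives
\begin{equation}\label{proj}
d_j(\pi_jz,\pi_lz)\le2D\qquad\text{for }z\in N_l\text{ and }j\le l.
\end{equation}

By (\ref{conf}) and (\ref{harnack}), the points $F_j(\xi,0)$ and $F_{j+1}(\xi,0)$ are at distance at most $C4^{-j}$. So for $\xi\in\Sigma=\partial X$ we may define
$$H(\xi,v)=\zeta(\xi)=\lim_{j\to\infty}F_j(\xi,0)\in Z.$$
Conversely, let $z\in Z$. By (\ref{proj}), the points $\pi_jz$ converge to some $\xi$ with $d_j(\pi_jz,\xi)\le2D$ for all $j$. Then $|z-F_j(\xi,0)|\le C4^{-j}$, so $z=\zeta(\xi)$. Thus $\zeta(\partial X)=Z$.

\begin{Le}\label{dist}
Let $\xi\in\partial X$, $p\in\ol X\setminus\{\xi\}$ and $v\in S^{k-1}$. Then
$$|H(p,v)-\zeta(\xi)|\asymp\omega_j(\zeta(\xi)),\qquad\text{where }j=\lfloor(p|\xi)_o/T\rfloor.$$
\end{Le}

\begin{proof}
Put $z=H(p,v)$ and $z_0=\zeta(\xi)$. If $d(o,p)\le1$, both sides are comparable to $1$. Otherwise let $x\in\Sigma$ be the direction of $p$, and let $l$ be the index of a shell containing $p$, with $l=\infty$ if $p\in\partial X$. By (\ref{proj}) and the definition of $H$, for every finite $i\le l$ we have $z\in N_i$ and
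\begin{equation}\label{track}
d_i(\pi_iz,x)\le3D,\qquad d_i(\pi_iz_0,\xi)\le3D.
\end{equation}

Let $i$ be the largest index not exceeding $l$ such that $d_i(x,\xi)\le6D+1+\mathrm{diam}(\Sigma,d_0)$. It is finite because $p\ne\xi$. Up to a bounded error, $(x|\xi)_o$ is the last radius at which the rays toward $x$ and $\xi$ are within a given distance of each other. By the curvature bounds, the same holds if this distance is measured inside the geodesic spheres. Since $(p|\xi)_o=\min\{d(o,p),(x|\xi)_o\}+O(1)$, we get $|i-j|\le C$. By (\ref{omega}) it is enough to prove $|z-z_0|\asymp\omega_i(z_0)$.

By (\ref{track}), the points $F_i^{-1}z$ and $F_i^{-1}z_0$ are at bounded distance. So (\ref{conf}) and (\ref{harnack}) give $|z-z_0|\le C\omega_i(z_0)$.

For the lower bound, note that $F_{i+1}^{-1}z_0\in\Sigma\times B_{1/2}$. The open ball of radius $\frac12$ about this point lies in the interior of $\Sigma\times B_1$. Since $F_{i+1}$ is an embedding, (\ref{conf}) and (\ref{harnack}) show that the image of this ball contains the ball of radius $\omega_{i+1}(z_0)/C$ about $z_0$. If $z$ were in this image, we would have $z\in\mathrm{int}\,N_{i+1}$ and hence $l\ge i+1$. Then (\ref{track}) would give $d_{i+1}(x,\xi)\le6D+\frac12$, contrary to the choice of $i$.
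\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{dist} shows that $H$ is continuous at the points of $\partial X\times S^{k-1}$ and that $\zeta$ is injective. Let $\xi,\eta,\eta'\in\partial X$ be distinct, and let $j,j'$ be the indices that the Lemma assigns to $\eta,\eta'$. Then
$$\frac{|\zeta(\eta)-\zeta(\xi)|}{|\zeta(\eta')-\zeta(\xi)|}\asymp\frac{\omega_j(\zeta(\xi))}{\omega_{j'}(\zeta(\xi))}\le\max\{4^{-(j-j')},\rho_*^{\,j-j'}\},$$
while the ratio of the visual distances is comparable to $e^{-T(j-j')}$. So $\zeta$ is power quasisymmetric. This proves (1) and, by Subsection \ref{ideal}, the last assertion. Part (2) was proved in Section \ref{constr}, since $Z=\zeta(\partial X)$.

Let $\gamma$ be $L$-biLipschitz. It extends to a homeomorphism of $\ol X$. The map $H$ is a quotient map whose only nontrivial fibers are the spheres $\{\xi\}\times S^{k-1}$. So the rule in (3) defines a homeomorphism $\hat\gamma$ of $S^m$. By (2), its dilatation on $S^m\setminus Z$ is bounded in terms of $n,m,b,L$.

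Now let $H(p,v)$ and $H(q,v')$ be at the same small distance from $\zeta(\xi)$. By Lemma \ref{dist} and (\ref{omega}), $|(p|\xi)_o-(q|\xi)_o|\le C$. By (\ref{gp}), the products $(\gamma p|\gamma\xi)_{\gamma o}$ and $(\gamma q|\gamma\xi)_{\gamma o}$ differ by at most $C(L)$. If the distance is small enough, then $\gamma p$ and $\gamma q$ are close to $\gamma\xi$. Moving the base point from $\gamma o$ to $o$ then changes both products by the same amount, up to a universal error, namely by the difference of the values of a Busemann function of $\gamma\xi$ at the two base points. By Lemma \ref{dist} again, $H(\gamma p,v)$ and $H(\gamma q,v')$ are at comparable distances from $\zeta(\gamma\xi)$. So the dilatation of $\hat\gamma$ is also bounded at every point of $Z$, and (3) follows.
\end{proof}

For $m=n+1$ the space $X\times S^0$ consists of two copies of $X$, and $H$ embeds each copy of $\ol X$. Stereographic projection from a point in the image of one copy of $X$ makes the image of the other a bounded domain in $\R^m$. This proves the first half of Theorem \ref{main1}.

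\section{Sharpness}\label{sharp}

In this Section we prove Theorem \ref{main3}, which contains the second half of Theorem \ref{main1}. Put $Q=1+(n-1)b$, so that $Q>n$ and $m\le Q$. The volume form of $X_b$ is $e^{Qt}dt\,dx$.

\begin{Le}
If $m>n$, no component of $X_b\times S^{m-n-1}$ is quasiconformally equivalent to a domain in $S^m$.
\end{Le}

\begin{proof}
Write the component as $\R\times Y$, where $Y$ is a component of $\R^n\times S^{m-n-1}$. Suppose $f$ is a quasiconformal embedding of it in $S^m\subset\R^{m+1}$, and put $f_t=f(t,\cdot)$. By the analytic description of quasiconformal maps \cite{V}, $f$ is locally in $W^{1,m}$ and $|df|^m$ is at most a constant times the absolute value of the Jacobian. So $|df|^m$ is integrable. In particular, with norms in $L^m(Y)$,
$$\int_0^\infty\Big(e^{Qt}\|\partial_tf_t\|^m+e^{(Q-m)t}\|\partial_{x_1}f_t\|^m\Big)dt<\infty.$$
By H\"older's inequality, $\int_0^\infty\|\partial_tf_t\|\,dt<\infty$. So $f_t$ converges along almost every ray $[0,\infty)\times\{y\}$ to a limit $f_\infty$, and $\|f_t-f_\infty\|\to0$. Since $Q\ge m$, we have $\|\partial_{x_1}f_t\|\to0$ along a sequence $t\to\infty$. Hence $f_\infty$ does not depend on $x_1$.

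For almost every $t$, all first derivatives of $f_t$ lie in $L^m(Y)$. Let $\phi$ be the product of a translation of $\R^n$ and a rotation of the sphere factor. Then $f_t\circ\phi-f_t$ lies in $L^m(Y)$, and therefore so does $f_\infty\circ\phi-f_\infty$. The latter does not depend on $x_1$, so it vanishes. Thus $f_\infty$ is constant almost everywhere.

By H\"older's inequality again, the rays over any subset of $Y$ of positive measure have positive $m$-modulus. The nonconstant curves in $S^m$ that converge to a given point have $m$-modulus zero. This contradicts the quasi-invariance of modulus \cite{V}.
\end{proof}

\begin{Le}
$X_b$ does not embed quasiisometrically in $\Hy^{m+1}$.
\end{Le}

\begin{proof}
Such an embedding induces a quasisymmetric embedding $f$ in $\R^m$ of the cube $I=[0,1]^n$ with the metric $|x_1-x_1'|+\sum_{i\ge2}|x_i-x_i'|^{1/b}$. Every quasisymmetric image of this cube has Hausdorff dimension at least $Q$ \cite{P2,Ty}. So $m=Q>n$, and $f(I)$ has dimension $m$.

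Porous subsets of $\R^m$ have dimension less than $m$. So there are balls $B^i$ of radii $r_i$ in which $f(I)$ is $(r_i/i)$-dense. Rescale $B^i$ to the unit ball. Using translations and the similarities $x\mapsto(\lambda x_1,\lambda^bx_2,\dots,\lambda^bx_n)$, rescale $f^{-1}(B^i)$ to a set of diameter $1$ containing the origin. The rescaled restrictions of $f^{-1}$ are uniformly quasisymmetric. A subsequence converges to an embedding of the unit ball of $\R^m$ in $\R^n$, which is impossible because $m>n$.
\end{proof}

\section{Examples}\label{examples}

We close with three illustrations.

\medskip\noindent
{\bf First Example.} Every Hadamard $3$-manifold with sectional curvature in a compact subinterval of $(-4,-1]$ is quasiconformally a Jordan domain in $\R^3$, and it embeds quasiisometrically in $\Hy^4$. Both conclusions fail for the metric $dt^2+e^{2t}dx^2+e^{4t}dy^2$, whose curvature lies in $[-4,-1]$.

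\medskip\noindent
{\bf Second Example.} Let $M$ be a closed $d$-manifold whose universal cover is $b$-pinched with $b<\frac{d-1}{d-2}$. By Theorem \ref{main2}, the group $\pi_1(M)$ acts on $S^d$ as a uniformly quasiconformal group. It preserves a topological $(d-1)$-sphere, acts freely and properly on the complement, and the quotient of the complement consists of two copies of $M$. For $d\ge4$ this applies to every sufficiently pinched Gromov--Thurston manifold \cite{GT}, although such a manifold carries no hyperbolic metric.

\medskip\noindent
{\bf Third Example.} For a pinched manifold whose curvature has bounded derivatives, the proof needs only that the left side of (\ref{room}) tends to $0$ uniformly as $T\to\infty$. In the complex hyperbolic plane the principal curvatures of the geodesic spheres are $\coth t$, $\coth t$ and $2\coth2t$, so this holds with $m=5$. Hence the product of the complex hyperbolic plane and a circle is quasiconformally equivalent to a domain in $S^5$, and $PU(2,1)$ acts on $S^5$ as a uniformly quasiconformal group.

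\end{document}
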